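\documentclass[cleveref]{lipics-v2021}

\hideLIPIcs
\nolinenumbers

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cost}{cost}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Deterministic \texorpdfstring{$(3+\varepsilon)$}{(3+ε)}-Approximation for the Edit Distance in Quasi-Strongly Subquadratic Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{A Deterministic \texorpdfstring{$(3+\varepsilon)$}{(3+ε)}-Approximation for the Edit Distance}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Approximation algorithms analysis}
\keywords{edit distance, derandomization, approximation algorithms}

\begin{document}
\maketitle

\begin{abstract}
The edit distance is the standard measure of how much two strings differ.
For strings of length $n$, the fastest known exact algorithms improve on quadratic time by only logarithmic factors.
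Since 2018, constant-factor approximations have been computable much faster [Chakraborty, Das, Goldenberg, Kouck\'y, and Saks; FOCS'18], but the algorithms depend on random sampling.
It has remained open whether a deterministic constant-factor approximation can save more than a polylogarithmic factor.

We show that it can.
For every fixed $\eps>0$ and over any ordered alphabet, we give a deterministic $(3+\eps)$-approximation that takes $n^2/2^{\Omega(\log^{1/4} n)}$ time and linear space.
The same running time would imply new circuit lower bounds if it were achieved by an exact algorithm, or by a deterministic constant-factor approximation for the longest common subsequence.

We build on the surrogates that van der Horst and Ophelders use to approximate the Fr\'echet distance: parts of one input are represented by pieces of the other input, whose mutual distances are precomputed.
Our main tool is a deterministic way to find such surrogates when errors add up.
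\end{abstract}

\section{Introduction}

The edit distance between two strings is the least number of insertions, deletions, and substitutions of letters that turn one into the other.
It is used throughout text processing and computational biology.
Unlike the Hamming distance, it recognizes two strings as similar when their common parts are shifted against each other.

Wagner and Fischer~\cite{WF74} described the textbook algorithm, which takes $O(n^2)$ time for strings of length $n$.
Masek and Paterson~\cite{MP80} and Grabowski~\cite{Gra16} saved up to two logarithmic factors by tabulating small subproblems.
There is good evidence that exact algorithms cannot do much better.
Backurs and Indyk~\cite{BI18} showed that a strongly-subquadratic algorithm, meaning one with running time $O(n^{2-\delta})$ for a constant $\delta>0$, would refute the orthogonal vectors hypothesis.
Abboud, Hansen, Vassilevska Williams, and Williams~\cite{AHVW16} showed that saving an arbitrarily large polylogarithmic factor would already prove that $\mathsf{NEXP}$ has no non-uniform $\mathsf{NC}^1$ circuits.

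These barriers have directed attention to approximation.
A distance of at most $k$ can be computed in $\tilde O(n+k^2)$ time~\cite{LMS98}, which gives a deterministic $c$-approximation in $\tilde O(n+n^2/c^2)$ time.
For constant $c$ this is still quadratic.
Following a quantum algorithm by Boroujeni, Ehsani, Ghodsi, HajiAghayi, and Seddighin~\cite{BEGHS21}, the first classical constant-factor approximation in strongly-subquadratic time was found by Chakraborty, Das, Goldenberg, Kouck\'y, and Saks~\cite{CDGKS20}.
Goldenberg, Rubinstein, and Saha~\cite{GRS20} obtained factor $3+o(1)$ in $n^{1.6+o(1)}$ time, and Andoni and Nosatzki~\cite{AN20} obtained a constant factor in $O(n^{1+\delta})$ time for every $\delta>0$.

Progress continued in 2026.
Mao and Rubinstein~\cite{MR26} gave a $(1+\eps)$-approximation in $n^2/2^{\log^{\Omega(1)} n}$ time, a bound they call \emph{quasi-strongly subquadratic}.
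Gorbachev~\cite{Gor26} reached factor three in strongly-subquadratic time, and a preprint by OpenAI~\cite{OAI26} gives a $(1+\eps)$-approximation in $n^{1+o(1)}$ expected time.

To our knowledge, all of these constant-factor algorithms use randomness.
A typical step samples a few blocks of one string and searches for their matches in the other.
No fixed choice of blocks can take the place of this sample, because the edits may be concentrated in exactly those blocks.
For closely related tasks, derandomization meets formal barriers.
Abboud and Backurs~\cite{AB17} showed that a deterministic strongly-subquadratic $(1+o(1))$-approximation for the longest common subsequence (LCS) implies new circuit lower bounds.
Chen, Goldwasser, Lyu, Rothblum, and Rubinstein~\cite{CGLRR19} derived such lower bounds even from a deterministic polylogarithmic approximation for LCS in $n^2/2^{\omega((\log\log n)^3)}$ time.
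For the edit distance the situation was unresolved: we know of no deterministic algorithm, for any constant factor, that beats quadratic time by more than a polylogarithmic factor.

A similar derandomization question was recently answered for the Fr\'echet distance between curves.
Cheng, Huang, and Zhang~\cite{CHZ25} gave a randomized constant-factor approximation in strongly-subquadratic time.
Van der Horst and Ophelders~\cite{HO26} then gave a deterministic $(3+\eps)$-approximation, and Huang, Wang, and Zhang~\cite{HWZ26} reduced the time to near-linear at a larger constant factor.
The key idea of~\cite{HO26} is to replace a part of one curve by a \emph{surrogate} made of pieces of the other curve.
A comparison between the two curves thereby becomes a comparison of one curve with itself, which can be prepared in advance.

\begin{table}[t]
\centering
\caption{\label{tab:results}Selected algorithms for the edit distance between strings of length at most $n$. Here $\eps$ and $\delta$ are arbitrary positive constants.}
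\begin{tabular}{l|l|c|l}
Running time & Apx.\ factor & Deterministic & Reference\\
\hline\rule{0pt}{2.6ex}%
$\tilde O(n^{12/7})$ & $O(1)$ & no & \cite{CDGKS20}\\
$n^{1.6+o(1)}$ & $3+o(1)$ & no & \cite{GRS20}\\
$O(n^{1+\delta})$ & $O_\delta(1)$ & no & \cite{AN20}\\
$n^2/2^{\log^{\Omega(1)} n}$ & $1+\eps$ & no & \cite{MR26}\\
$n^{1+o(1)}$ expected & $1+\eps$ & no & \cite{OAI26}\\
\hline\rule{0pt}{2.6ex}%
$O(n^2\log\log n/\log^2 n)$ & $1$ & yes & \cite{MP80,Gra16}\\
$\tilde O(n+n^2/c^2)$ & $c$ & yes & \cite{LMS98}\\
$n^2/2^{\Omega(\log^{1/4} n)}$ & $3+\eps$ & yes & \cref{thm:main}\\
$n^2/2^{\Omega(\log^{1/8} n)}$ & $3+o(1)$ & yes & \cref{cor:little_o}
\end{tabular}
\end{table}

\subparagraph*{Results.}
We carry surrogates over to strings, and obtain a deterministic $(3+\eps)$-approximation for the edit distance in quasi-strongly subquadratic time; see \cref{tab:results}.
In particular, the running time is $O(n^2/\log^c n)$ for every constant $c$.
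It is therefore in the range where the barriers of~\cite{AHVW16,CGLRR19} apply to the exact edit distance and to approximate LCS.
It is not strongly subquadratic, and that stronger goal remains open.

The core of the paper is a deterministic data structure, developed in \cref{sec:surrogates}.
It preprocesses a string of length $O(m)$ in quasi-polynomial time.
Given any query string of length $m$, it then approximates the distance between the two in $\tilde O(m^{11/6})$ time, up to a factor $3+\eps$ and a small additive term.
In \cref{sec:approximation} we build this data structure on short pieces of one input and query it with short blocks of the other.
\Cref{sec:discussion} relates our techniques to earlier ones.

\section{Decomposing the edit distance}
\label{sec:decomposing}

We write $\ed(u,y)$ for the edit distance between strings $u$ and $y$. It is a metric.
For a string $\sigma$ and $0\le p\le q\le|\sigma|$, the \emph{piece} $\sigma[p,q]$ consists of the letters at positions $p+1,\dots,q$.
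Pieces may be empty, and we represent them by their endpoints.
Logarithms are to base $2$.
We use three standard facts.
\begin{description}
\item[(E1)] We have $\bigl||u|-|y|\bigr|\le\ed(u,y)\le\max\{|u|,|y|\}$.
\item[(E2)] Let $y=y_1\cdots y_k$, with $k\geq 1$ and all $y_j$ non-empty. Then $\ed(u,y)$ is the minimum of $\sum_j\ed(u_j,y_j)$ over all factorizations $u=u_1\cdots u_k$ into possibly empty strings. The distance and an optimal factorization can be computed in $O((|u|+1)|y|)$ time~\cite{WF74}.
\item[(E3)] Given $K\ge1$, we can compute $\ed(u,y)$, or conclude that it exceeds $K$, in $O((|u|+|y|)K)$ time and linear space~\cite{Ukk85}.
\end{description}

\subparagraph*{Decompositions.}
Let $\tau=\tau_1\cdots\tau_k$ be cut into non-empty \emph{blocks}.
A \emph{decomposition} of $\sigma$ is a sequence $P$ of positions $0=p_0\le p_1\le\dots\le p_k=|\sigma|$, and
\[
\cost(P)=\sum_{j=1}^k\ed(\sigma[p_{j-1},p_j],\tau_j).
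\]
For an integer $\Delta\ge1$, the \emph{$\Delta$-grid} of $\sigma$ consists of $|\sigma|$ and the multiples of $\Delta$ in $[0,|\sigma|]$.
A decomposition is \emph{$\Delta$-aligned} if all its positions lie on this grid.
As in~\cite{BEGHS21,CDGKS20}, little is lost by considering only aligned decompositions.

\begin{lemma}\label{lem:rounding}
Every decomposition has cost at least $\ed(\sigma,\tau)$.
Some $\Delta$-aligned decomposition has cost at most $\ed(\sigma,\tau)+2k\Delta$.
\end{lemma}
\begin{proof}
By (E2), the minimum cost of a decomposition is $\ed(\sigma,\tau)$.
Take one of minimum cost, and round $p_1,\dots,p_{k-1}$ down to multiples of $\Delta$.
This preserves their order.
Suppose that a piece $\sigma[p,q]$ becomes $\sigma[p',q']$.
Both arise from $\sigma[p',q]$ by deleting fewer than $\Delta$ letters, so their distance is below $2\Delta$.
By the triangle inequality, each of the $k$ terms of the cost grows by at most $2\Delta$.
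\end{proof}

\section{Input assumptions}
\label{sec:assumptions}

We work on a word RAM with words of $\Theta(\log n)$ bits, where $n$ bounds the lengths of the input strings.
Letters come from a totally ordered set of any size, and two letters can be compared in constant time.
The time bounds in \cref{sec:surrogates} assume that addresses in the tables built there fit in a word.
This holds in \cref{sec:approximation}, where these tables have size at most $\sqrt n$.

\begin{remark}
Equality tests alone would not suffice, by a standard adversary argument.
Consider a deterministic algorithm that only tests letters for equality, and reports a value between $\ed(\sigma,\tau)$ and $c\cdot\ed(\sigma,\tau)$.
Let $k=\lfloor n/(4c)\rfloor$.
Run the algorithm on two strings of length $n$ whose $2n$ letters are all distinct, so that it reports at least $n$.
Suppose that it makes fewer than $k^2$ tests.
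Then for some shift $s\in\{1,\dots,k\}$, it tests position $i$ of $\tau$ against position $i+s$ of $\sigma$ for fewer than $k$ values of $i$.
Making each untested pair at this shift equal changes no test outcome, but lowers the distance to at most $3k<n/c$.
Hence $\Omega(n^2/c^2)$ tests are needed.
\end{remark}

\section{Computing surrogates}
\label{sec:surrogates}

In this section we preprocess a short string $\sigma$, so that its distance to a query string $\tau$ can be approximated quickly.
Fix $\eps\in(0,1]$ and a power of two $b\ge2$, and set
\[
m=b^6,\qquad w=b^5,\qquad \Delta=b^4,\qquad h=\log w.
\]
We assume that $|\sigma|\le2m$ and $|\tau|=m$.
We cut $\tau$ into $b$ blocks $\tau_1,\dots,\tau_b$ of length $w$.
Throughout the section all decompositions are $\Delta$-aligned, and $\OPT$ is their minimum cost.
By \cref{lem:rounding},
\begin{equation}\label{eq:opt}
\ed(\sigma,\tau)\le\OPT\le\ed(\sigma,\tau)+2w.
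\end{equation}

The cost of one decomposition can be evaluated in $O(mw)=O(m^{11/6})$ time by (E2).
We will generate polylogarithmically many decompositions, one of which costs little more than $3\OPT$.
To this end, we let pieces of $\sigma$ stand in for parts of $\tau$ at all scales.
The choices made at different scales need not agree.
In \cref{sub:proposals} we show that their disagreement matters only as far as it is visible in the distances to other pieces of $\sigma$.
In \cref{sub:prices} we make the visible disagreement small on average.
In \cref{sub:tables} we show that the required choices can be precomputed from $\sigma$ alone.

\subsection{Surrogates and proposals}
\label{sub:proposals}

\begin{definition}
A \emph{surrogate} is a pair $s=(u(s),r(s))$, where $u(s)$ is a piece of $\sigma$ and $r(s)\in\{0,\dots,2m\}$ is its \emph{budget}.
It is \emph{valid} for a string $y$ if $\ed(u(s),y)\le r(s)$.
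The \emph{excess} of two surrogates is
\[
\ex(s,t)=\max\{0,\ \ed(u(s),u(t))-r(s)-r(t)\}.
\]
\end{definition}
There are at most $N=(2m+1)^3$ surrogates, and their excesses do not depend on $\tau$.
The \emph{concatenation} of $s=(\sigma[p,q],r)$ and $s'=(\sigma[q,q'],r')$ is $s\cdot s'=(\sigma[p,q'],r+r')$.
It is defined only if the first piece ends where the second begins and $r+r'\le2m$.

\begin{lemma}\label{lem:excess}
The excess has the following properties.
\begin{enumerate}
\item If $s$ and $t$ are valid for the same string, then $\ex(s,t)=0$.
\item If $\ex(s,\rho)=\ex(t,\rho)=0$, then $\ex(s,t)\le2r(\rho)$.
\item If $s\cdot s'$ and $t\cdot t'$ are defined, then $\ex(s\cdot s',t\cdot t')\le\ex(s,t)+\ex(s',t')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first property is the triangle inequality through the common string.
For the second, the triangle inequality through $u(\rho)$ gives $\ed(u(s),u(t))\le r(s)+r(t)+2r(\rho)$.
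For the third, the distance between the concatenated pieces is at most
\[
\ed(u(s),u(t))+\ed(u(s'),u(t'))\le\ex(s,t)+\ex(s',t')+r(s\cdot s')+r(t\cdot t').\qedhere
\]
\end{proof}

\subparagraph*{The query forest.}
On the letters of each block of $\tau$ we build a complete binary tree.
The resulting forest has $b$ roots, $h+1$ levels, and fewer than $2m$ nodes.
The children of an internal node $v$ are called $v0$ and $v1$.
We write $\tau(v)$ for the string spelled by the leaves below $v$.
Any decomposition provides valid surrogates for all nodes.

\begin{lemma}\label{lem:lifting}
Given a decomposition $P$, we can compute in $O(mw)$ time a surrogate $P_v$ for each node $v$, such that
\begin{itemize}
\item $P_v$ is valid for $\tau(v)$,
\item $P_v=P_{v0}\cdot P_{v1}$ if $v$ is internal,
\item $u(P_v)$ is the $j$-th piece of $P$ if $v$ is the $j$-th root, and
\item on each level of the forest, the budgets $r(P_v)$ sum to $\cost(P)$.
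\end{itemize}
\end{lemma}
\begin{proof}
Let $u_j$ be the $j$-th piece of $P$.
Apply (E2) to $u_j$ and the factorization of $\tau_j$ into single letters.
Give each leaf its factor of $u_j$, with the distance between this factor and the letter of the leaf as budget.
These budgets sum to $\ed(u_j,\tau_j)$, which is at most $2m$ by (E1).
We can therefore define the surrogates of the internal nodes by concatenation.
They are valid because the edit distance is subadditive under concatenation.
\end{proof}

\subparagraph*{Proposals.}
Our algorithm repeatedly improves a \emph{reference decomposition} $R$.
Fix $R$ and the surrogates $R_v$ of \cref{lem:lifting}, and let $e_v=r(R_v)$.
Then
\begin{equation}\label{eq:budgets}
\sum_v e_v=(h+1)\cost(R).
\end{equation}
We cannot afford to determine which surrogates are valid for $\tau(v)$.
Instead, we call a surrogate $s$ \emph{plausible at $v$} if $\ex(s,R_v)=0$.
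By \cref{lem:excess}, every surrogate that is valid for $\tau(v)$ is plausible at $v$, and
\begin{equation}\label{eq:range}
0\le\ex(s,t)\le2e_v\qquad\text{for all $s$ and $t$ that are plausible at $v$.}
\end{equation}

\begin{definition}\label{def:proposal}
A \emph{proposal} assigns to each node $v$ a \emph{request} $\alpha_v$ and an \emph{offer} $\beta_v$.
Both are surrogates that are plausible at $v$, and they satisfy the following conditions.
\begin{enumerate}
\item The pieces requested at the roots, from left to right, form a decomposition of $\sigma$.
\item If $v$ is internal, then $\beta_v=\alpha_{v0}\cdot\alpha_{v1}$.
\item If $v$ is a leaf, then $\beta_v$ is valid for $\tau(v)$.
\end{enumerate}
The \emph{gap} at $v$, as seen from a surrogate $t$, is $G_v(t)=\ex(\alpha_v,t)-\ex(\beta_v,t)$.
\end{definition}
The request and the offer of a node may lie in unrelated parts of $\sigma$, and gaps may be negative.
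For the analysis, let $P^*$ be a decomposition of cost $\OPT$, with surrogates $P^*_v$ as in \cref{lem:lifting}.
The next lemma shows that only the gaps seen from these surrogates matter.

\begin{lemma}\label{lem:gaps}
Let $P$ be the decomposition requested at the roots of a proposal. Then
\[
\cost(P)\le2\OPT+\sum_{v\text{ root}}r(\alpha_v)+\sum_v G_v(P^*_v).
\]
\end{lemma}
\begin{proof}
We claim that $\ex(\alpha_v,P^*_v)$ is at most the sum of $G_x(P^*_x)$ over all nodes $x$ in the subtree of $v$.
By definition,
\[
\ex(\alpha_v,P^*_v)=G_v(P^*_v)+\ex(\beta_v,P^*_v).
\]
If $v$ is a leaf, then $\beta_v$ and $P^*_v$ are both valid for $\tau(v)$, so the last term is zero.
If $v$ is internal, then $\beta_v=\alpha_{v0}\cdot\alpha_{v1}$ and $P^*_v=P^*_{v0}\cdot P^*_{v1}$.
By \cref{lem:excess}, the last term is then at most $\ex(\alpha_{v0},P^*_{v0})+\ex(\alpha_{v1},P^*_{v1})$.
The claim follows by induction.

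For a root $v$, the triangle inequality gives
\begin{align*}
\ed(u(\alpha_v),\tau(v))
&\le\ed(u(\alpha_v),u(P^*_v))+\ed(u(P^*_v),\tau(v))\\
&\le\ex(\alpha_v,P^*_v)+r(\alpha_v)+2r(P^*_v).
\end{align*}
We sum over the roots and apply the claim.
The budgets $r(P^*_v)$ of the roots add up to $\OPT$.
\end{proof}

\subsection{Pricing the surrogates}
\label{sub:prices}

Since $P^*$ is unknown, we control the gaps seen from all plausible surrogates at once.
We do so with the multiplicative weights method~\cite{AHK12}, run separately at every node.
Set
\[
\eta=\frac{1}{\lceil16(h+1)/\eps\rceil}
\qquad\text{and}\qquad
T=\frac{\lceil\log N\rceil}{\eta^2}=O(\eps^{-2}\log^3 m).
\]
We choose one proposal in each of $T$ rounds, and mark the objects of round $i$ with a superscript~$i$.
At the start of round $i$, each surrogate $t$ that is plausible at $v$ has \emph{weight}
\[
\omega^i_v(t)=\prod_{\ell<i}\Bigl(1+\eta\,\frac{G^\ell_v(t)}{2e_v}\Bigr).
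\]
If $e_v=0$, all weights at $v$ are $1$ instead.
The weights are positive by~\eqref{eq:range}.
The \emph{price} of a plausible surrogate $s$ at $v$ is its weighted average excess,
\[
f^i_v(s)=\frac{\sum_t\omega^i_v(t)\ex(s,t)}{\sum_t\omega^i_v(t)}.
\]
Both sums range over the surrogates that are plausible at $v$, which include $R_v$.
The following lemma is the usual regret bound, and holds however the proposals are chosen.

\begin{lemma}\label{lem:regret}
For every node $v$ and every surrogate $t$ that is plausible at $v$,
\[
\frac1T\sum_{i=1}^T G^i_v(t)\le\frac1T\sum_{i=1}^T\bigl(f^i_v(\alpha^i_v)-f^i_v(\beta^i_v)\bigr)+4\eta e_v.
\]
\end{lemma}
\begin{proof}
If $e_v=0$, then both sides are zero by~\eqref{eq:range}.
Otherwise, let $x_i(t')=G^i_v(t')/(2e_v)$ for each plausible $t'$.
These values lie in $[-1,1]$.
Their average under the weights $\omega^i_v$ is
\[
\bar x_i=\frac{f^i_v(\alpha^i_v)-f^i_v(\beta^i_v)}{2e_v}.
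\]
The total weight at $v$ is initially at most $N$, and round $i$ multiplies it by $1+\eta\bar x_i\le\exp(\eta\bar x_i)$.
On the other hand, $1+z\ge\exp(z-z^2)$ for $|z|\le1/2$.
Comparing the final weight of $t$ with the final total weight gives
\[
\exp\Bigl(\eta\sum_i x_i(t)-\eta^2T\Bigr)\le\omega^{T+1}_v(t)\le N\exp\Bigl(\eta\sum_i\bar x_i\Bigr).
\]
Because $\ln N\le\eta^2T$, it follows that $\sum_i x_i(t)\le\sum_i\bar x_i+2\eta T$.
Multiplying by $2e_v/T$ proves the lemma.
\end{proof}

Together, \cref{lem:gaps,lem:regret} tell us what to minimize.
The \emph{value} of a proposal in round $i$ is
\[
\Lambda^i=\sum_{v\text{ root}}r(\alpha_v)+\sum_v\bigl(f^i_v(\alpha_v)-f^i_v(\beta_v)\bigr).
\]
Setting $\alpha_v=\beta_v=P^*_v$ for all $v$ defines a proposal, by \cref{lem:lifting}.
Its prices cancel, so its value is $\OPT$ in every round.
We call a proposal \emph{cheap} if its value is at most $\OPT+b$.
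The additive term leaves room for rounding prices to integers.

\begin{lemma}\label{lem:improvement}
Suppose that the proposal of every round is cheap, and let $P^i$ be the decomposition requested in round $i$.
Then $\min_i\cost(P^i)\le3\OPT+b+\frac{\eps}{4}\cost(R)$.
\end{lemma}
\begin{proof}
Each $P^*_v$ is valid for $\tau(v)$, and hence plausible at $v$.
We average \cref{lem:gaps} over the rounds, and apply \cref{lem:regret} at each node $v$ with $t=P^*_v$.
This yields
\[
\frac1T\sum_{i=1}^T\cost(P^i)\le2\OPT+\frac1T\sum_{i=1}^T\Lambda^i+4\eta\sum_v e_v.
\]
The middle term is at most $\OPT+b$.
By~\eqref{eq:budgets}, the last term is $4\eta(h+1)\cost(R)\le\frac{\eps}{4}\cost(R)$.
\end{proof}

\subsection{A data structure for cheap proposals}
\label{sub:tables}

Maintaining the weights explicitly would take far more than quadratic time.
However, they have a short description.
The \emph{state} of node $v$ at the start of round $i$ is the sequence
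\[
(R_v,\ \alpha^1_v,\beta^1_v,\ \dots,\ \alpha^{i-1}_v,\beta^{i-1}_v),
\]
which consists of fewer than $2T$ surrogates.
Together with $\sigma$, the state determines which surrogates are plausible at $v$, and all their weights and prices.
No further knowledge of $\tau$ is needed.
We can thus tabulate our decisions for all states before seeing a query.

\begin{lemma}\label{lem:tables}
In $N^{O(T)}$ time we can build a data structure on $\sigma$ with the following property.
Given $\tau$ and the states of all nodes at the start of a round, it reports a cheap proposal for that round in $O(mwT)$ time.
\end{lemma}
\begin{proof}
We omit the superscript of the round.
Regrouping the value of a proposal gives
\[
\Lambda=\sum_{v\text{ root}}\bigl(r(\alpha_v)+f_v(\alpha_v)\bigr)
+\sum_{v\text{ internal}}\bigl(f_{v0}(\alpha_{v0})+f_{v1}(\alpha_{v1})-f_v(\beta_v)\bigr)
-\sum_{v\text{ leaf}}f_v(\beta_v).
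\]
This partitions the requests and offers into groups.
The requests of the roots form one group, each internal node $v$ has the group $\{\alpha_{v0},\alpha_{v1},\beta_v\}$, and each leaf $v$ has the group $\{\beta_v\}$.
Every constraint in \cref{def:proposal} involves a single group.
We may therefore minimize the contribution of each group independently.
Each group has a feasible choice, namely the one given by $P^*$.

\subparagraph*{Preprocessing.}
We sort the letters of $\sigma$.
The \emph{code} of a letter is the position of its first occurrence in $\sigma$, or $0$ if there is none.
The distance between a piece $u$ and a single letter is $|u|-1$ if the letter occurs in $u$, and $\max\{|u|,1\}$ otherwise.
Hence the code of a letter determines which surrogates are valid for it.
We compute the excess of all pairs of surrogates, and build three tables.
\begin{enumerate}
\item For each state and each code, we store an optimal offer for a leaf with that state and code.
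\item For each triple of states, we store an optimal choice of $(\alpha_{v0},\alpha_{v1},\beta_v)$, given that $v$, $v0$, and $v1$ have those states.
\item For each state and each surrogate $s$, we store whether $s$ is plausible and, if so, its price rounded down to an integer.
\end{enumerate}
An entry stays blank if one of its states lists an implausible surrogate, or if no feasible choice exists.
Queries never access such entries.

A key consists of at most $6T$ symbols, each with at most $N$ possible values.
We store each table as a trie with arrays of children, so a lookup takes $O(T)$ time.
An entry is computed by trying at most $N^2$ choices.
With exact rational arithmetic, this takes time polynomial in $N$ and $T$.
The total preprocessing time is $N^{O(T)}$.

\subparagraph*{Queries.}
We find the codes of the letters of $\tau$ by binary search.
One lookup per node in the first two tables then solves the groups of all leaves and internal nodes optimally.
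This takes $O(mT)$ time in total.

It remains to choose the requests of the roots.
The $\Delta$-grid of $\sigma$ has $O(b^2)$ positions.
For each root $v$ and each pair $p\le q$ of grid positions, we minimize $r(s)+\lfloor f_v(s)\rfloor$ over the plausible surrogates $s$ with $u(s)=\sigma[p,q]$.
The minimum is $\infty$ if there is no such surrogate.
Trying all budgets takes $O(b\cdot b^4\cdot m)=O(mw)$ lookups in the third table.
A dynamic program over roots and grid positions then finds, in $O(b^5)$ time, the decomposition for which these minima have the smallest sum.

Rounding changes each of the $b$ prices by less than $1$.
The contribution of the roots is thus within $b$ of the smallest possible, and all other groups are solved exactly.
As some proposal has value $\OPT$, ours has value at most $\OPT+b$.
\end{proof}

We can now describe the full query algorithm.
An \emph{improvement step} starts from a reference decomposition $R$, and computes the surrogates $R_v$ with \cref{lem:lifting}.
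It then performs $T$ rounds.
Each round obtains a cheap proposal from \cref{lem:tables}, appends the requests and offers to the states, and evaluates the cost of the requested decomposition exactly.
The best of these $T$ decompositions becomes the new reference.
One step takes $O(mwT^2)$ time.

We start from an arbitrary decomposition, whose cost is at most $|\sigma|+|\tau|\le3m$ by (E1).
We perform $\lceil\log 3m\rceil$ improvement steps, all with the same tables, and report the cost $D$ of the final reference.
By \cref{lem:rounding}, we have $D\ge\ed(\sigma,\tau)$.
Iterating \cref{lem:improvement} gives
\[
D\le\frac{3\OPT+b}{1-\eps/4}+\Bigl(\frac{\eps}{4}\Bigr)^{\lceil\log 3m\rceil}\cdot3m
\le(3+\eps)\OPT+\frac{4b}{3}+1,
\]
where we use that $(3+\eps)(1-\eps/4)\ge3$ for $\eps\le1$.
By~\eqref{eq:opt}, and since $4b/3+1\le w$, it follows that $D\le(3+\eps)\ed(\sigma,\tau)+9w$.
Substituting $w=m^{5/6}$ and the values of $N$ and $T$, we have proved the following.

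\begin{theorem}\label{thm:oracle}
Let $\eps\in(0,1]$, let $m=b^6$ for a power of two $b\ge2$, and let $|\sigma|\le2m$.
There is an absolute constant $C\ge1$ such that we can deterministically preprocess $\sigma$ in at most $2^{C\eps^{-2}\log^4 m}$ time and space to support the following queries.
Given any string $\tau$ of length $m$, we deterministically compute an integer $D$ with
\[
\ed(\sigma,\tau)\le D\le(3+\eps)\ed(\sigma,\tau)+9m^{5/6}
\]
in $O(\eps^{-4}m^{11/6}\log^7 m)$ time.
\end{theorem}

\section{Approximating the edit distance}
\label{sec:approximation}

Now let $\sigma$ and $\tau$ be arbitrary strings of length at most $n$.
The preprocessing of \cref{thm:oracle} is too slow to apply to all of $\sigma$.
Following the plan of~\cite{CHZ25,HO26}, we apply it to short pieces only, and query each piece with every block of $\tau$.
\Cref{sub:combining} combines the answers into an estimate with a small additive error.
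\Cref{sub:space} reduces the space, and \cref{sub:multiplicative} removes the additive error.

\subsection{Combining the queries}
\label{sub:combining}

Let $a\ge2$ be a power of two, and set $m=a^{18}$, so that $b=a^3$.
We say that $a$ is \emph{affordable} for $\eps$ if $2^{C\eps^{-2}\log^4 m}\le\sqrt n$.
In that case $a\le m\le\sqrt n$, and therefore $m\le n/a$.

\begin{lemma}\label{lem:additive}
Let $\eps\in(0,1]$ and let $a$ be affordable for $\eps$.
In $O(\eps^{-4}n^2(\log^7 a)/a)$ time, we can deterministically compute a value between $\ed(\sigma,\tau)$ and $(3+\eps)\ed(\sigma,\tau)+16n/a$.
\end{lemma}
\begin{proof}
If $|\tau|<m$, we compute the distance exactly in $O(nm)=O(n^2/a)$ time.
Otherwise, let $\tau'=\tau_1\cdots\tau_k$ be the longest prefix of $\tau$ that consists of blocks of length $m$.
Then $km\le n$, and $\ed(\sigma,\tau')$ differs from $\ed(\sigma,\tau)$ by less than $m$.

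We use the $(m/a)$-grid of $\sigma$.
A piece between two grid positions is \emph{short} if its length is at most $2m$, and \emph{long} otherwise.
There are $O(na/m)$ grid positions, and $O(a)$ short pieces end at each of them.
We build the data structure of \cref{thm:oracle} on every short piece.

For grid positions $p\le q$ and a block $\tau_j$, we define an estimate $D_j(p,q)$.
If $\sigma[p,q]$ is short, it is the answer to a query with $\tau_j$.
If $\sigma[p,q]$ is long, it is $q-p$.
In the latter case, (E1) places the true distance between $(q-p)/2$ and $q-p$.
In both cases we thus have
\[
\ed(\sigma[p,q],\tau_j)\le D_j(p,q)\le(3+\eps)\ed(\sigma[p,q],\tau_j)+9m/a^3.
\]
Let $F$ be the minimum of $\sum_j D_j(p_{j-1},p_j)$ over all $(m/a)$-aligned decompositions of $\sigma$.
By \cref{lem:rounding},
\[
\ed(\sigma,\tau')\le F\le(3+\eps)\Bigl(\ed(\sigma,\tau')+\frac{2n}{a}\Bigr)+\frac{9n}{a^3}
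\le(3+\eps)\ed(\sigma,\tau')+\frac{11n}{a}.
\]
We report $F+m$.
This is at least $\ed(\sigma,\tau)$ and at most $(3+\eps)\ed(\sigma,\tau)+5m+11n/a$.
The claimed bound follows from $m\le n/a$.

To compute $F$, set $F_0(0)=0$ and $F_0(q)=\infty$ for all grid positions $q>0$.
For $j\ge1$, let
\begin{equation}\label{eq:dp}
F_j(q)=\min\Bigl\{\min_{q-2m\le p\le q}\bigl(F_{j-1}(p)+D_j(p,q)\bigr),\ \ q+\min_{p<q-2m}\bigl(F_{j-1}(p)-p\bigr)\Bigr\},
\end{equation}
where $p$ ranges over grid positions and an empty minimum is $\infty$.
Then $F=F_k(|\sigma|)$.
The second inner minimum is a prefix minimum, which we maintain as $q$ increases.
Evaluating~\eqref{eq:dp} therefore adds only constant amortized time per query.

There are $O(na^2/m)=O(n)$ short pieces.
Preprocessing them takes $O(n^{3/2})=O(n^2/a)$ time.
Each is queried $k\le n/m$ times.
Since $m^{11/6}=m^2/a^3$, the queries take
\[
O\Bigl(\frac{na^2}{m}\cdot\frac nm\cdot\eps^{-4}\,\frac{m^2}{a^3}\log^7 m\Bigr)
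=O\Bigl(\eps^{-4}\,\frac{n^2\log^7 a}{a}\Bigr)
\]
time in total.
\end{proof}

\subsection{Reducing the space}
\label{sub:space}

The data structures need not all exist at the same time.
We process the grid positions $q$ from left to right.
At position $q$, we build the data structures for the $O(a)$ short pieces that end there.
We then compute $F_1(q),\dots,F_k(q)$ in this order, and discard the data structures.
They occupy $O(a\sqrt n)=O(n)$ space.

A query needs $O(m^2+mT)$ working space.
This is $O(n)$, because $m\le\sqrt n$ and affordability implies $T=O(\log n)$.
For~\eqref{eq:dp} we keep the $k$ prefix minima and the values $F_j(p)$ at the last $O(a)$ grid positions, which takes $O(ka)=O(n)$ space.
Each data structure is still built only once.
Thus the algorithm of \cref{lem:additive} runs in $O(n)$ space within the same time bound.

\subsection{Removing the additive error}
\label{sub:multiplicative}

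The additive error matters only when the distance is small, and small distances can be computed exactly.
Given $\eps\in(0,1]$, let $a\geq 2$ be the largest power of two that is affordable for $\eps/2$.
If there is none, then $\eps^2\log n=O(1)$, and the textbook algorithm in its linear-space form meets the bounds of \cref{thm:main} below.
Otherwise, we have $\log a=\Theta((\eps^2\log n)^{1/4})$.

We first apply (E3) with $K=\lceil32n/(\eps a)\rceil$, which takes $O(n^2/(\eps a))$ time.
If this finds the distance, we report it.
If not, then $16n/a\le\frac{\eps}{2}\ed(\sigma,\tau)$.
In that case \cref{lem:additive}, applied with $\eps/2$, reports a value of at most $(3+\eps)\ed(\sigma,\tau)$.
As $\log^7 a=O(\sqrt a)$, the total time is $O(\eps^{-4}n^2/\sqrt a)$.
This proves our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ for which the following holds.
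Given $\eps\in(0,1]$ and strings $\sigma$ and $\tau$ of length at most $n$ over an ordered alphabet, we can deterministically compute a value between $\ed(\sigma,\tau)$ and $(3+\eps)\ed(\sigma,\tau)$ in
\[
O\Bigl(\eps^{-4}\,n^2\big/2^{c(\eps^2\log n)^{1/4}}\Bigr)\text{ time and }O(n)\text{ space.}
\]
For fixed $\eps$, the running time is $n^2/2^{\Omega(\log^{1/4} n)}$.
\end{theorem}
The parameter $\eps$ may depend on $n$. Choosing $\eps=1/\lceil\log^{1/4} n\rceil$ gives:

\begin{corollary}\label{cor:little_o}
The edit distance has a deterministic $(3+o(1))$-approximation that runs in $n^2/2^{\Omega(\log^{1/8} n)}$ time.
\end{corollary}

\section{Discussion}
\label{sec:discussion}

We take the outline of our algorithm from van der Horst and Ophelders~\cite{HO26}, who in turn build on Cheng, Huang, and Zhang~\cite{CHZ25}.
Short pieces of one input are compared with themselves in advance, and the other input is accessed through surrogates.
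The factor three also arises as in~\cite{HO26}, from two uses of the triangle inequality.
The main difference lies in finding the surrogates.
For the Fr\'echet distance every part of a curve must be matched well, and a greedy search for leftmost matchings succeeds.
For the edit distance a good alignment may leave some blocks without any good match, and one such block can derail a greedy search.
We instead choose surrogates at all scales, and reconcile the scales through prices.

Several other ingredients have precedents.
The use of the triangle inequality to speed up edit distance approximation goes back to~\cite{BEGHS21,CDGKS20}.
Tabulation goes back to~\cite{MP80}, where tables are indexed by the contents of the blocks, which limits blocks to logarithmic length.
Our tables are indexed by a few pieces of the preprocessed string, and allow blocks of length $2^{\Theta(\log^{1/4} n)}$.
Indyk~\cite{Ind04} used tables indexed by substrings of the stored data for nearest neighbor search, losing a factor of three on each level of a recursion.
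\Cref{lem:gaps} loses this factor only once.
Relaxing constraints and enforcing them on average through multiplicative weights is a classical way to solve linear programs~\cite{PST95,AHK12}.
Our contribution is the choice of constraints.
We do not ask the request and offer of a node to coincide, but compare them only through their excess with other surrogates.
This suffices for the approximation, and it keeps the number of rounds polylogarithmic.

We have not obtained a deterministic constant-factor approximation in strongly-subquadratic time.
In our approach the sole obstacle is the preprocessing time in \cref{thm:oracle}.
If it were polynomial in $m$, then \cref{sec:approximation} would apply with $a=n^{\Omega(1)}$.
More generally, preprocessing in $2^{O(\log^\kappa m)}$ time would give a running time of $n^2/2^{\Omega(\log^{1/\kappa} n)}$.
Our value $\kappa=4$ comes from $O(\log^3 m)$ rounds, each of which adds $O(\log m)$ bits to a state.
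We do not know whether either bound can be reduced.

\end{document}
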